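\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Typ}{Typ}

\title{Optimal exponents for size-Ramsey numbers of structurally sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $n$-vertex graph of maximum degree $\Delta$ and treewidth $t$ has $k$-color size-Ramsey number $O(nt^{1-2/\Delta+\eps})$, for all fixed $k$, $\Delta$ and $\eps>0$ and with no restriction on $t$. This improves the bound $\tilde O(nt^{1-1/\Delta})$ of Dragani\'c, Kaufmann, Munh\'a Correia, Petrova and Steiner. The exponent $1-2/\Delta$ is best possible for individual graphs when $t\le e^{c\sqrt{\log n}}$, and for every $t$ if one host has to serve all such graphs. The case $t=n$ gives $n^{2-2/\Delta+o(1)}$, which improves the best known general bound for every $\Delta\ge3$. For bounded-degree graphs in a proper minor-closed class, and for grids of any fixed dimension, we obtain the almost linear bound $n^{1+o(1)}$. The previous bounds were $\tilde O(n^{3/2-1/(2\Delta)})$ for planar graphs and $O(n^{5/4})$ for the square grid. Our hosts are built from Hamming graphs, and the embedding is guided by a family of partitions of the target graph into parts of bounded size.
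\end{abstract}

\section{Introduction}
By Ramsey's theorem~\cite{Ramsey}, any given graph $H$ appears in a single color once the edges of a large enough clique are colored with $k$ colors. Much sparser graphs can have the same property. We write $G\xrightarrow{k}H$, and call $G$ a \emph{host} for $H$, if each $k$-coloring of $E(G)$ contains a monochromatic copy of $H$. The least number of edges in such a host is the \emph{size-Ramsey number} $\hat r_k(H)$, first studied by Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS}.

Most work on this parameter concerns $n$-vertex graphs whose maximum degree is at most a constant $\Delta$. Among these, the size-Ramsey number is $O(n)$ for paths~\cite{Beck}, for trees~\cite{FP} and for graphs of bounded treewidth~\cite{Berger,KLWY}. R\"odl and Szemer\'edi~\cite{RS} showed that it can be superlinear already for $\Delta=3$, and Tikhomirov~\cite{Tik} raised their lower bound to $ne^{c\sqrt{\log n}}$. It is a conjecture of R\"odl and Szemer\'edi that some bounded-degree graphs need $n^{1+c}$ edges.

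The first subquadratic upper bound, $n^{2-1/\Delta+o(1)}$, is due to Kohayakawa, R\"odl, Schacht and Szemer\'edi~\cite{KRSS}. It was improved by Dragani\'c and Petrova~\cite{DP} for $\Delta=3$ and by Allen and B\"ottcher~\cite{AB} for $\Delta\ge4$. The current record was obtained very recently by Campos, Dahia, Marciano and Mota~\cite{CDMM}, who used containers to show that
\begin{equation}\label{eq:record}
\hat r_k(H)=O\Big(n^{2-\frac{2(\Delta-1)}{\Delta^2+\Delta-4}}\log^3n\Big).
\end{equation}
Dragani\'c, Kaufmann, Munh\'a Correia, Petrova and Steiner~\cite{DKMPS} connected these two lines of research by letting the treewidth $t$ grow with $n$. They proved that $\hat r_k(H)=O(nt\log n)$, and that $\hat r_k(H)=\tilde O(nt^{1-1/\Delta})$ when $t=\Omega(e^{\sqrt{\log n}})$. Our main result lowers the exponent of $t$ to its optimal value and removes the condition on $t$. We say that $H$ has \emph{density at most $D$} if $e(H')\le D\,v(H')$ for all $H'\subseteq H$.

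\begin{thm}\label{thm:main}
Let $k,\Delta\ge2$ be integers, and let $D\ge1$ and $\eps>0$. There is a constant $C$ such that the following hold for every $n$-vertex graph $H$ of maximum degree at most $\Delta$ and treewidth at most $t$, where $t\ge1$.
\begin{itemize}
\item $\hat r_k(H)\le Cnt^{1-2/\Delta+\eps}$.
\item If $H$ has density at most $D$, then $\hat r_k(H)\le Cnt^{1-1/D+\eps}$.
\end{itemize}
\end{thm}

The theorem is new even for $t=n$, where it is polynomially stronger than~\eqref{eq:record} for all $\Delta\ge3$. For instance, the exponent drops from $3/2$ to $4/3$ when $\Delta=3$, and from $13/8$ to $3/2$ when $\Delta=4$.

\begin{cor}\label{cor:general}
For fixed $k,\Delta\ge2$, every $n$-vertex graph $H$ of maximum degree at most $\Delta$ has $\hat r_k(H)\le n^{2-2/\Delta+o(1)}$.
\end{cor}

Our upper bounds hold in the \emph{partition universal} form: one host works for all the graphs in question, and in each coloring one color class contains all of them. In this form Corollary~\ref{cor:general} has the right exponent, since a graph needs $\Omega(n^{2-2/\Delta})$ edges merely to contain all $n$-vertex graphs of maximum degree $\Delta$~\cite{ACKRRS}. By adapting the arguments of~\cite{RS,Tik}, we show that the same is true of Theorem~\ref{thm:main} for every $t$, and that for small $t$ the exponent is forced by a single graph.

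\begin{thm}\label{thm:lower}
For every $\Delta\ge3$ there is $c>0$ such that the following hold for all integers $n\ge2$ and $1\le t\le n$. Let $\mathcal H$ be the family of $n$-vertex graphs of maximum degree at most $\Delta$ and treewidth at most $t$.
\begin{itemize}
\item If $G\xrightarrow{2}H$ for all $H\in\mathcal H$, then $e(G)\ge cnt^{1-2/\Delta}$.
\item If $t\le e^{c\sqrt{\log n}}$, then $\hat r_2(H)\ge cnt^{1-2/\Delta}$ for some $H\in\mathcal H$.
\end{itemize}
\end{thm}

The main application in~\cite{DKMPS} was a bound of $\tilde O(n^{3/2-1/(2\Delta)})$ for proper minor-closed classes, and in particular for planar graphs. For the square grid, Conlon, Nenadov and Truji\'c~\cite{CNT} had proved the better bound $O(n^{5/4})$. We show that the correct exponent is $1$ in both cases. A class $\cG$ is \emph{hyperfinite} if it is closed under subgraphs and, for each $\delta>0$, there is $B$ such that every $H\in\cG$ has a set of at most $\delta v(H)$ vertices whose removal leaves components of order at most $B$. By the recursive splitting argument of Lipton and Tarjan~\cite{LT}, every subgraph-closed class with balanced separators of size $O(n^{1-\beta})$, for some $\beta>0$, is hyperfinite. This includes all proper minor-closed classes~\cite{AST}. The finite subgraphs of the grid $\mathbb Z^d$ also form a hyperfinite class, as one sees by cutting along a randomly shifted family of boxes.

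\begin{thm}\label{thm:hyper}
Let $\cG$ be a hyperfinite class, let $k,\Delta\ge2$ and let $\eps>0$. There is a constant $C$ such that $\hat r_k(H)\le Cnt^{\eps}$ for every $n$-vertex $H\in\cG$ of maximum degree at most $\Delta$ and treewidth at most $t$, where $t\ge1$. In particular, bounded-degree graphs from a proper minor-closed class, and grids of any fixed dimension, have size-Ramsey number $n^{1+o(1)}$ or less.
\end{thm}

Two gaps remain. We cannot remove the factor $t^\eps$, so it is still open whether grids and bounded-degree planar graphs have linear size-Ramsey numbers. We also cannot extend the second part of Theorem~\ref{thm:lower} to $t=n^{\Omega(1)}$, which would prove the conjecture of R\"odl and Szemer\'edi.

As in~\cite{DKMPS}, our host is a blow-up of a bounded-degree Ramsey graph for a thickened tree. The difference is in what replaces the edges. Instead of a random bipartite graph, we use two copies of $[M]^Q$, with $Q$ a constant, and join two strings if they agree in about an $\alpha$-fraction of the coordinates. Each coordinate of an embedding of $H$ then comes from a partition of $V(H)$ into small parts, and each edge has to lie inside a part for an $\alpha$-fraction of these partitions. Product hosts and decompositions of this kind were used for uncolored universality by Alon and Capalbo~\cite{AC} and by Alon, Dodson, Jackson, McCarty, Nenadov and Southern~\cite{ADJMNS}. Our task is to make them withstand a coloring.

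\medskip\noindent\textbf{Organization.}
Section~\ref{sec:structure} constructs the partitions. In Section~\ref{sec:proof} we turn them into Ramsey bounds and deduce Theorems~\ref{thm:main} and~\ref{thm:hyper}. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}. The proof of one embedding lemma is postponed to the appendix.

\medskip\noindent\textbf{Notation.}
We write $[n]=\{1,\dots,n\}$, and $\tilde O$ hides powers of $\log n$. For edge weights $w$ and a set $E'$ of edges, $w(E')=\sum_{e\in E'}w_e$. The distance from an edge is the distance from its nearer end. For a tree $T$, the graph $T\boxtimes K_s$ is obtained by replacing each node with an $s$-clique and each edge with a complete bipartite graph.

\section{Structural results}\label{sec:structure}
A partition of $V(H)$ \emph{keeps} an edge if both of its ends lie in the same part.

\begin{defn}
A \emph{$(q,a,b)$-system} for $H$ is a sequence of $q$ partitions of $V(H)$ into parts of size at most $b$, such that every edge of $H$ is kept by exactly $a$ of the partitions.
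\end{defn}

The word ``exactly'' matters, because an edge of our host may be colored according to the number of coordinates in which its ends agree. The goal of this section is the following lemma.

\begin{lem}\label{lem:systems}
Let $\Delta\ge2$ and $\eps>0$.
\begin{enumerate}
\item[(i)] For every $D\ge1$ there are positive integers $q,a,b$ with $1/D-\eps\le a/q\le1$ such that every graph of maximum degree at most $\Delta$ and density at most $D$ has a $(q,a,b)$-system.
\item[(ii)] For every hyperfinite class $\cG$ there are positive integers $q,a,b$ with $1-\eps\le a/q\le1$ such that every $H\in\cG$ of maximum degree at most $\Delta$ has a $(q,a,b)$-system.
\end{enumerate}
\end{lem}

Throughout the section, $H$ has maximum degree at most $\Delta$ and edge set $E\neq\varnothing$. A random partition of $V(H)$ is \emph{$R$-local} if its parts have size at most $R$, and it is a function of independent random variables $(\omega_v)_{v\in V(H)}$ such that whether an edge $e$ is kept depends only on the $\omega_v$ with $v$ within distance $R$ of $e$. We first show that it suffices to find local random partitions with roughly the right marginals.

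\begin{lem}\label{lem:local}
Given $\Delta,R,L\in\mathbb N$, $0<\alpha\le1$ and $\eps>0$, there are positive integers $q,a,b$ with $\alpha/(1+10\Delta\eps)\le a/q\le1$ and the following property. If $H$ has $R$-local random partitions $\cP_1,\dots,\cP_L$ such that
\[
\Big|\frac1L\sum_{i=1}^L\Pr[\cP_i\text{ keeps }e]-\alpha\Big|\le\eps\qquad\text{for all }e\in E,
\]
then $H$ has a $(q,a,b)$-system.
\end{lem}
\begin{proof}
Let $q_0\ge1/\eps$ be a large multiple of $L$, and take $q_0/L$ copies of each $\cP_i$, all independent. By Hoeffding's inequality, the number of these partitions that keep a given edge lies outside $[(\alpha-2\eps)q_0,(\alpha+2\eps)q_0]$ with probability at most $2e^{-2\eps^2q_0}$. This event is mutually independent of the corresponding events for edges at distance more than $2R$. If $q_0$ is large in terms of $\Delta,R,\eps$, the Lov\'asz local lemma gives an outcome in which none of them occurs.

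Let $a=\lceil(\alpha+2\eps)q_0\rceil$ and $q'=\lfloor5\eps q_0\rfloor$. Every edge $e$ is now kept $a-n_e$ times, where $0\le n_e\le q'$. Split $E$ into $2\Delta$ matchings. For each matching and each $j\in[q']$, add the partition whose non-singleton parts are the edges $e$ of the matching with $n_e\ge j$. The result is a $(q,a,b)$-system with $b=\max\{R,2\}$ and $q=q_0+2\Delta q'$, and $a\le q\le(1+10\Delta\eps)q_0$.
\end{proof}

We will find the random partitions by duality, so we need to handle arbitrary edge weights $w\in\mathbb R^E$. The next lemma reduces this to weights of a single order of magnitude. Let $L\ge2$ be an integer and let $z_v=\max_{e\ni v}|w_e|$, with $z_v=0$ if $v$ is isolated. For $i\in[L]$ and $j\in\mathbb Z$ put $\lambda_{i,j}=L^{i+jL}$ and define the \emph{window}
\[
W_{i,j}=\{v:\lambda_{i,j}\le z_v<L^L\lambda_{i,j}\}.
\]
For fixed $i$, the windows partition $\{v:z_v>0\}$. Let $E_i$ be the set of edges contained in none of the windows $W_{i,j}$, $j\in\mathbb Z$.

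\begin{lem}\label{lem:windows}
We have $\sum_j\lambda_{i,j}|W_{i,j}|\le2\|w\|_1$ for each $i$, and $\frac1L\sum_{i=1}^L\sum_{e\in E_i}|w_e|\le\frac{3\Delta}L\|w\|_1$.
\end{lem}
\begin{proof}
The first bound follows from $\sum_vz_v\le2\|w\|_1$. For the second, consider an edge $e=uv$ with $w_e\ne0$ and $z_u\ge z_v$. If $z_u>Lz_v$, then $|w_e|<z_u/L$, so these edges have total absolute weight at most $2\Delta\|w\|_1/L$. Otherwise $(z_v,z_u]$ contains at most one power of $L$, and so $e\in E_i$ for at most one $i$.
\end{proof}

We can already treat hyperfinite classes. The distribution obtained in the first half of the proof is known from work on fractional fragility~\cite{Dvorak,RWZ}, and the second half is correlated sampling as in~\cite{KT}.

\begin{proof}[Proof of Lemma~\ref{lem:systems}(ii)]
Let $\eta>0$ be small, fix $L\ge4\Delta/\eta$, and let $B$ be given by hyperfiniteness for $\delta=L^{-L-1}/2$. Given weights $w\ge0$, choose $i$ with $w(E_i)\le3\Delta\|w\|_1/L$. From each $H[W_{i,j}]$ remove at most $\delta|W_{i,j}|$ vertices so that the remaining components have order at most $B$. The edges at the removed vertices have weight at most $\sum_j\delta|W_{i,j}|\Delta L^L\lambda_{i,j}\le\Delta\|w\|_1/L$. Take the components as parts and make all other vertices singletons. This partition fails to keep edges of total weight at most $\eta\|w\|_1$. By the minimax theorem, there is a distribution on partitions into connected sets of size at most $B$ under which each edge is kept with probability at least $1-\eta$.

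Let $p_S$ be the probability that $S$ is a part. Then $\sum_{S\ni v}p_S=1$ for every vertex $v$, and $\sum_{S\supseteq e}p_S\ge1-\eta$ for every edge $e$. Give the sets $S$ with $p_S>0$ independent exponential clocks of rate $p_S$. Let every vertex select the set containing it whose clock rings first, and group the vertices by their selections. This random partition is $2B$-local. It keeps $uv$ whenever the first clock among the sets meeting $\{u,v\}$ belongs to a set containing both vertices, which has probability at least $(1-\eta)/(1+\eta)\ge1-2\eta$. Now apply Lemma~\ref{lem:local} to this single random partition, with $\alpha=1$ and error $2\eta$.
\end{proof}

For part (i) the marginals must be bounded from both sides, so the weights may be negative. We use a version of Kruskal's greedy algorithm that is driven by average weights. Let $B\ge2$ and $J\ge1$ be integers, let $\delta>0$, and suppose that $E$ is ordered and that $|w_e|\le J\delta$ for all $e$.

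\medskip\noindent\textbf{The merging procedure.}
We maintain a partition of $V(H)$ whose parts are \emph{open} or \emph{closed}, starting from open singletons. Let $Z$ be the union of the closed parts. The \emph{blocks} are the open parts and the set $Z$. A \emph{bundle} is a nonempty set $E(X,Y)$ consisting of all edges between two distinct blocks. There are phases $j=J,J-1,\dots,1$, and in each phase all edges are examined once, in order. If the examined edge lies in a bundle $E(X,Y)$ with $m$ edges and weight at least $j\delta m$, we make one of the following moves. Otherwise we do nothing.
\begin{enumerate}
\item[(M1)] If $X$ and $Y$ are open, unite them. The new part is closed if it has at least $B$ vertices, and open otherwise.
\item[(M2)] If one of the blocks, say $Y$, is $Z$, then $X$ is adjacent to at most $m$ closed parts. Add $X$ to one of these, choosing each with probability exactly $1/m$. With the remaining probability, $X$ becomes a closed part by itself.
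\end{enumerate}
Open parts are always connected. Blocks only ever merge, and they evolve deterministically.

\begin{lem}\label{lem:merge}
Suppose that $H$ has density at most $D\ge1$, and let $\alpha=(1-1/B)/D$. The expected weight of the edges kept by the final partition is at least $\alpha\,(w(E)-\delta|E|)$.
\end{lem}
\begin{proof}
We first claim that at the end of phase $j$ every bundle $\beta$ has average weight less than $j\delta$. Each $e\in\beta$ lay in some bundle $\beta_e\subseteq\beta$ when it was examined in this phase. The average weight of $\beta_e$ is less than $j\delta$, as otherwise $e$ would now be inside a block. Since blocks only merge, any two of the sets $\beta_e$ are nested or disjoint. The maximal ones therefore partition $\beta$, and the claim follows.

Let $I_j$ be the set of edges inside blocks at the end of phase $j$, and put $I_{J+1}=\varnothing$ and $I_0=E$. For $0\le j\le J$, the set $I_j\setminus I_{j+1}$ is a union of bundles that exist at the end of phase $j+1$ (at the start, if $j=J$). So its weight is at most $(j+1)\delta|I_j\setminus I_{j+1}|$. Summing over $j$ gives
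\begin{equation}\label{eq:total}
w(E)\le\delta|E|+\delta\sum_{j=1}^J|I_j|.
\end{equation}

Give a move (M1) the score $m$ and a move (M2) the score $1$. A move (M1) keeps the whole bundle, and a move (M2) keeps each edge of the bundle with probability exactly $1/m$. Hence a move in phase $j$ raises the expected kept weight by at least $j\delta$ times its score. If $s_j$ is the total score up to the end of phase $j$, the expected kept weight at the end is thus at least $\delta\sum_{j=1}^Js_j$.

The moves that build an open part $X$ have total score $e(H[X])\ge|X|-1$. A set $X$ that enters $Z$ through (M1) has $|X|\ge B$ and has collected a score of at least $|X|-1\ge(1-1/B)|X|$. A set $X$ that enters through (M2) has collected at least $|X|$. Since $e(H[Z])\le D|Z|$ and $\alpha\le1$, at the end of phase $j$ we have
\[
s_j\ge\sum_{X\text{ open}}e(H[X])+(1-1/B)|Z|\ge\alpha|I_j|.
\]
Together with~\eqref{eq:total}, this proves the lemma.
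\end{proof}

The minimax theorem would now give a random partition with the right marginals, but possibly not a local one. We use Brouwer's theorem instead.

\begin{proof}[Proof of Lemma~\ref{lem:systems}(i)]
Let $0<\eta<1/2$ be small. Fix integers $B\ge1/\eta$ and $L\ge4\Delta/\eta$, and put $J=L^{L+1}$ and $\alpha=(1-1/B)/D$. Color $E$ with $c=c(\Delta,B)$ colors so that edges of the same color are at distance more than $2B$, and order the edges by color. For $w\in\mathbb R^E$ and $i\in[L]$, define a random partition $\cP_i(w)$ by running the merging procedure on each $H[W_{i,j}]$ with $\delta=\lambda_{i,j}/L$. Vertices in no window are left as singletons.

This is a local rule. Name each part after one of its vertices: in (M1) the smaller of the two names survives, in some fixed order, and in (M2) the set $X$ takes the name of the part it joins, if any. Let each vertex record its window, the name of its part, and whether that part is open. The initial record of a vertex depends only on the weights of its edges. Open parts are connected and have fewer than $B$ vertices. So examining $e$ uses one fresh random number and involves only the weights and records within distance $B$ of $e$. Edges of the same color can therefore be examined simultaneously, in all windows at once. There are $Jc$ such rounds, and in each of them information, including names, travels a distance of at most $2B+1$. Consequently there is $R=R(\Delta,\eta)$ such that $\cP_i(w)$ is $R$-local whenever the weights $w_e$ are themselves independent random variables.

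Define $x(w)\in[0,1]^E$ by $x_e(w)=\frac1L\sum_i\Pr[\cP_i(w)\text{ keeps }e]$. By Lemmas~\ref{lem:merge} and~\ref{lem:windows},
\[
\langle w,x(w)\rangle\ge\frac\alpha L\sum_{i=1}^L\Big(w(E\setminus E_i)-\sum_j\frac{\lambda_{i,j}}L\cdot\frac{\Delta|W_{i,j}|}2\Big)\ge\alpha\,w(E)-\eta\|w\|_1.
\]
Let $\zeta$ be uniform on $[-\eta/|E|,\eta/|E|]^E$ and put $u(w)=\alpha\one-\mathbb E\,x(w+\zeta)$. The map $u$ is continuous, being the average of a bounded measurable function over a translated box. As $\|\zeta\|_1\le\eta$, applying the last inequality to $w+\zeta$ gives
\[
\langle w,u(w)\rangle\le\eta(1+\eta)+\eta\le3\eta\qquad\text{whenever }\|w\|_1\le1.
\]
Let $\Pi$ be the Euclidean projection onto the $\ell_1$ unit ball. By Brouwer's theorem there is $w^*$ in this ball with $w^*=\Pi(w^*+u(w^*))$. This means that $\langle w-w^*,u(w^*)\rangle\le0$ for all $w$ in the ball. Maximizing over $w$, we get
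\[
\|u(w^*)\|_\infty\le\langle w^*,u(w^*)\rangle\le3\eta.
\]
So the $R$-local random partitions $\cP_i(w^*+\zeta)$ satisfy the hypothesis of Lemma~\ref{lem:local} with error $3\eta$. We obtain a system with $a/q\ge(1-\eta)/\big(D(1+30\Delta\eta)\big)$, and this is at least $1/D-\eps$ for small $\eta$.
\end{proof}

\section{Proof of main result}\label{sec:proof}
We use three results from the literature. A \emph{$T$-partition} of $H$, where $T$ is a tree, is a partition of $V(H)$ into \emph{bags} indexed by the nodes of $T$, such that every edge lies inside a bag or between the bags of two adjacent nodes. The first result sharpens the structural lemma of~\cite{DKMPS}.

\begin{thm}[Distel and Wood~{\cite[Theorem 2]{DW}}]\label{thm:DW}
Let $H$ be a graph with at least one edge, treewidth at most $t$ and maximum degree at most $\Delta$. Then $H$ has a $T$-partition with bags of size at most $18(t+1)\Delta$, for some tree $T$ of maximum degree at most $6\Delta$ with at most $\max\{v(H)/(2t+2),1\}$ nodes.
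\end{thm}

The second is due to Berger, Kohayakawa, Maesaka, Martins, Mendon\c{c}a, Mota and Parczyk~\cite{Berger}. We state it in the form recorded in~\cite[Theorem 3.1]{DKMPS}.

\begin{thm}[\cite{Berger}]\label{thm:Berger}
For all $K,\Delta,t\in\mathbb N$ there is $C$ such that, for all large $N$, some graph $\cR$ with at most $CN$ vertices and maximum degree at most $C$ satisfies $\cR\xrightarrow{K}J$ for every $N$-vertex graph $J$ of maximum degree at most $\Delta$ and treewidth at most $t$.
\end{thm}

The third is the same-set hitting theorem of H\k{a}z\l{}a, Holenstein and Mossel. Conditions (a) and (b) below are their conditions $\alpha(\cP)>0$ and $\rho(\cP)<1$. The case $\ell=1$ is trivial.

\begin{thm}[{\cite[Theorem 3.2]{HHM}}]\label{thm:HHM}
Let $\Omega$ be a finite set and let $X=(X^1,\dots,X^\ell)$ be a random element of $\Omega^\ell$ whose entries all have the same distribution $\pi$. Suppose that
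\begin{enumerate}
\item[(a)] $\Pr[X=(x,\dots,x)]>0$ for each $x\in\Omega$, and
\item[(b)] there are no $j\in[\ell]$, $\varnothing\ne S\subsetneq\Omega$ and $S'\subseteq\Omega^{\ell-1}$ such that, almost surely, $X^j\in S$ if and only if $(X^i)_{i\ne j}\in S'$.
\end{enumerate}
Then for every $\mu>0$ there is $c>0$ such that the following holds for all $Q$. If $X_1,\dots,X_Q$ are independent copies of $X$ and $A\subseteq\Omega^Q$ has $\pi^Q(A)\ge\mu$, then with probability at least $c$ we have $(X_1^j,\dots,X_Q^j)\in A$ for all $j\in[\ell]$.
\end{thm}

\subsection{Key lemma and proofs of Theorems~\ref{thm:main} and~\ref{thm:hyper}}
Both upper bounds come from one statement, which converts systems of partitions into hosts.

\begin{lem}\label{lem:key}
For all positive integers $k,\Delta,q,a,b$ with $a\le q$, and all $\eps>0$, there is $C$ with the following property. For all integers $1\le t\le n$ there is a graph $G$ with at most $Cnt^{1-a/q+\eps}$ edges such that $G\xrightarrow{k}H$ for every graph $H$ that has at most $n$ vertices, maximum degree at most $\Delta$, treewidth at most $t$, and a $(q,a,b)$-system.
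\end{lem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:hyper}]
We may assume that $t\le n$. Apply Lemma~\ref{lem:systems} and then Lemma~\ref{lem:key}, each with $\eps/2$. Part (i) of Lemma~\ref{lem:systems} gives the second bound in Theorem~\ref{thm:main}, and the first bound is the case $D=\Delta/2$. Part (ii) gives Theorem~\ref{thm:hyper}.

For the partition universal form, take the host for $kn$ vertices. If each color $i$ missed some graph $H_i$ of the family, then the disjoint union of $H_1,\dots,H_k$ would have no monochromatic copy. But this union also has a $(q,a,b)$-system and obeys the same bounds on degree and treewidth, a contradiction.
\end{proof}

\subsection{Templates and resampling}
To prove Lemma~\ref{lem:key}, we first map a bounded quotient of $H$ monochromatically into a small random sample of the host. We then spread this map out to an embedding without changing any colors. The next lemma handles the first step.

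\begin{lem}\label{lem:template}
For all positive integers $k,f,q,a$ with $a\le q$, and all $0<\eps<1$, there are $Q$ and $m$ such that the following holds. Let $F$ be a graph on $[f]$ with at least one edge and with a $(q,a,f)$-system $\cQ_1,\dots,\cQ_q$. Let $\chi:[m]^Q\times[m]^Q\to[k]$. Then there is a map $g=(g_1,\dots,g_Q):[f]\to[m]^Q$ such that
\begin{enumerate}
\item[(i)] $\chi(g(u),g(v))$ is the same for all edges $uv$ of $F$, written with $u<v$;
\item[(ii)] for every edge $uv$, the strings $g(u)$ and $g(v)$ agree in at least $(a/q-\eps)Q$ coordinates;
\item[(iii)] at least $(1-\eps)Q$ indices $i$ are \emph{fine}, meaning that the nonempty fibers of $g_i$ either form one of the partitions $\cQ_j$, or are all singletons except for at most one pair.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a random partition of $[f]$ as follows. With probability $\eps/4$ each, take the partition with one part, the partition into singletons, or the partition whose only non-singleton part is a uniformly random edge of $F$. Otherwise take $\cQ_j$ for a uniformly random $j$. Give the parts distinct labels from $[f]$ uniformly at random, and let $\phi:[f]\to[f]$ send each vertex to the label of its part. For an edge $e=uv$ with $u<v$, put
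\[
X^e=\sgn(\phi(v)-\phi(u))\in\Omega=\{-1,0,1\}.
\]

We check that $X=(X^e)_{e\in E(F)}$ satisfies the hypotheses of Theorem~\ref{thm:HHM}. Each $X^e$ is symmetric. As every edge is kept by exactly $a$ of the $\cQ_j$, the probability that $X^e=0$ does not depend on $e$, and it exceeds $a/q-\eps$. So all $X^e$ have the same distribution $\pi$. The constant maps, the identity and the order-reversing bijection witness (a). For (b), fix $e=uv$ and take a bijection $\phi$ with $\phi(v)=\phi(u)+1$. Exchanging these two values, or making them equal, gives maps that also have positive probability, and this changes no $X^{e'}$ with $e'\ne e$. Thus one value of $(X^{e'})_{e'\ne e}$ is compatible with all three values of $X^e$, which proves (b). Let $c>0$ be given by Theorem~\ref{thm:HHM} for $\mu=1/k$.

Let $g=(\phi_1,\dots,\phi_Q)$ consist of independent copies of $\phi$. By the law of large numbers, if $Q$ is large then (ii) and (iii) both hold with probability greater than $1-c$. There are finitely many choices of $F$ and its system, so we can fix one $Q$ that works for all of them.

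Now let $m$ be large. Apply the product Ramsey theorem~\cite[Section 5.1]{GRS} once for each of the $3^Q$ sign patterns. This gives $f$-element sets $S_1,\dots,S_Q\subseteq[m]$ such that, for $z,z'\in\prod_iS_i$, the value $\chi(z,z')$ depends only on the pattern $(\sgn(z_i'-z_i))_{i\in[Q]}$. Identify each $S_i$ with $[f]$, preserving the order. Some color corresponds to a set $A\subseteq\Omega^Q$ of patterns with $\pi^Q(A)\ge1/k$. By Theorem~\ref{thm:HHM}, with probability at least $c$ the patterns of all edges of $F$ under $g$ lie in $A$, and then (i) holds. So some outcome satisfies (i), (ii) and (iii).
\end{proof}

For the second step we need some terminology. Fix $L,K,M\in\mathbb N$ and $y\in[M]^L$. Consider a finite set of \emph{variables}, each belonging to a \emph{class} in $[L]$. A \emph{constraint} is a pair $(\Xi,c)$, where $\Xi$ is a set of variables of distinct classes and $c:[M]^L\to[K]$. Suppose that some variables have been given values in $[M]$. Let $y^\Xi$ be obtained from $y$ by writing the value of each assigned variable of $\Xi$ into the coordinate given by its class. The constraint is \emph{satisfied} if $c(y^\Xi)=c(y)$.

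All constraints are satisfied if every variable of class $j$ takes the value $y_j$. The following lemma says that for a typical $y$ there are many other solutions. It is a form of dependent random choice, close to the embedding of sparse hypergraphs by Conlon, Fox and Sudakov~\cite{CFS}, and we prove it in the appendix.

\begin{lem}\label{lem:resample}
For all $L,K,d\in\mathbb N$ and $\delta>0$ there is $\gamma>0$ such that the following holds for every $M$. To each set $\cC$ of at most $d$ functions $[M]^L\to[K]$ one can associate a set $\Typ(\cC)\subseteq[M]^L$ of size at least $(1-\delta)M^L$, so that the following is true.

Let $y\in[M]^L$, and consider a finite list of constraints. Suppose that each variable occurs in at most $d$ constraints, and that the functions of these constraints belong to some set $\cC$, depending on the variable, with $y\in\Typ(\cC)$. Then the variables can be assigned one at a time, in non-decreasing order of class, so that at each step we may choose freely among at least $\gamma M$ values, and at the end all constraints are satisfied.
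\end{lem}

\subsection{Proof of Lemma~\ref{lem:key}}
We may assume that $\Delta,b\ge2$ and $\eps\le1/2$, and it suffices to prove the lemma with $6\eps$ in the exponent. Put $\alpha=a/q$.

\medskip\noindent\textbf{Constants and the host.}
Let
\[
d_0=6\Delta,\qquad B=\Delta^{b+1},\qquad h=3B(d_0+1),\qquad f=hB(b\Delta+1)^q.
\]
Let $Q$ and $m$ be given by Lemma~\ref{lem:template}, and put $L=Qm$ and $K=k^{m^{2Q}}$. Let $\tau=\lceil\tau_0n/t\rceil$, where $\tau_0\ge1$ is a large constant. By Theorem~\ref{thm:Berger} there is a graph $\cR$, with at most $C_1\tau$ vertices and maximum degree at most $C_1$, such that
\[
\cR\xrightarrow{K+1}T'\boxtimes K_{3B}
\]
for every $\tau$-node tree $T'$ of maximum degree at most $d_0^3+1$. Here $C_1\ge2$ is an integer constant. Fix a linear order $\prec$ on $V(\cR)$. Let $\gamma$ be given by Lemma~\ref{lem:resample} with $d=\max\{b\Delta,C_1^{b+2}\}$ and $\delta=1/(2C_1)$. Finally, set
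\[
s=72\Delta d_0^2t,\qquad\Gamma=\big\lceil s^{1/((1-\eps)Q)}\big\rceil,\qquad M=\lceil2b\Gamma/\gamma\rceil.
\]
Only $\tau,\cR,s,\Gamma$ and $M$ depend on $n$ or $t$.

The host $G$ has vertex set $V(\cR)\times[M]^Q$. Two vertices $(\rho,x)$ and $(\rho',x')$ are adjacent if $\rho\rho'\in E(\cR)$ and the strings $x,x'$ agree in at least $(\alpha-\eps)Q$ coordinates. Then
\[
e(G)\le e(\cR)\,2^QM^{(2-\alpha+\eps)Q}=O\big(\tau s^{(2-\alpha+\eps)/(1-\eps)}\big)=O\big(nt^{1-\alpha+6\eps}\big).
\]
Fix a $k$-coloring of $E(G)$, and extend it to all pairs of vertices by giving non-edges the color $1$. Let $H$ be as in the lemma, with a $(q,a,b)$-system $\cP_1,\dots,\cP_q$. We may assume that $H$ has an edge.

\medskip\noindent\textbf{Step 1: a random sample.}
Identify $[L]$ with $[Q]\times[m]$, ordered lexicographically. For $y\in[M]^L$ and $z\in[m]^Q$ write $y[z]=(y_{1,z_1},\dots,y_{Q,z_Q})\in[M]^Q$. For an edge $\rho\rho'$ of $\cR$ with $\rho\prec\rho'$, let $c_{\rho\rho'}(y)$ be the function
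\[
[m]^Q\times[m]^Q\to[k],\qquad(z,z')\mapsto\text{the color of the pair }\{(\rho,y[z]),(\rho',y[z'])\}.
\]
There are $K$ such functions, so we regard $c_{\rho\rho'}$ as a map $[M]^L\to[K]$. For $\rho\in V(\cR)$, let $\cC_\rho$ consist of the maps belonging to edges within distance $b$ of $\rho$. Then $|\cC_\rho|\le d$. Call $\rho$ \emph{bad} if $y\notin\Typ(\cC_\rho)$. For a uniformly random $y$, the expected number of bad vertices is at most $\delta C_1\tau=\tau/2$. Fix $y$ for which fewer than $\tau$ vertices are bad.

\medskip\noindent\textbf{Step 2: mapping $H$ to $\cR$.}
By Theorem~\ref{thm:DW}, $H$ has a $T$-partition with bags of size at most $36\Delta t$, where $T$ has maximum degree at most $d_0$ and at most $n/t$ nodes. Root $T$, and let the \emph{level} of a node be its depth modulo $3$. Deleting the edges from nodes of level $2$ to their children splits $T$ into \emph{pieces}. A piece has at most $2d_0^2$ nodes, so its bags contain at most $s$ vertices in total. Contracting the pieces gives a tree of maximum degree at most $d_0^3+1$. Attach a path to one of its leaves to obtain a tree $T'$ with exactly $\tau$ nodes.

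Give an edge $\rho\rho'$ of $\cR$ the color $K+1$ if it has a bad end, and the color $c_{\rho\rho'}(y)$ otherwise. There is a monochromatic copy of $T'\boxtimes K_{3B}$. It contains a matching of size $\tau$, so its color is not $K+1$. Hence it has no bad vertices, and $c_{\rho\rho'}(y)$ is one and the same function $\chi$ for all of its edges.

Greedily choose $\kappa_0:V(H)\to[B]$ so that distinct vertices at distance at most $b$ get distinct values. Each piece corresponds to a $3B$-clique in our copy. Split this clique into three groups of $B$ vertices, one for each level, so that the $B$ largest vertices under $\prec$ form the group of level $1$. For $v\in V(H)$, let $r(v)$ be the $\kappa_0(v)$-th vertex in the group given by the piece and the level of its bag. Then $r$ is a homomorphism from $H$ to our copy. Its fibers have size at most $s$, and distinct vertices at distance at most $b$ have distinct images.

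Orient each edge of $H$ from $u$ to $v$, where $r(u)\prec r(v)$. We claim that every directed path has at most $h$ vertices. All neighbors of a vertex in a bag of level $1$ belong to the same piece. By the choice of the groups, a directed path that reaches such a bag never leaves it. Until then, the path stays in the bags of one component of $T$ minus its nodes of level $1$. Such a component is the root, or a node of level $2$ with its children. So the whole path meets at most $d_0+1$ pieces. Since $r$ is injective along it, the claim follows. Let $\mathrm{ht}(v)\in[h]$ be the number of vertices in a longest directed path ending at $v$.

\medskip\noindent\textbf{Step 3: the template.}
For each $j\in[q]$, color the parts of $\cP_j$ with $b\Delta+1$ colors so that distinct parts joined by an edge get distinct colors. Let $\kappa_j(v)$ be the color of the part containing $v$, and put
\[
\psi(v)=\big(\mathrm{ht}(v),\kappa_0(v),\kappa_1(v),\dots,\kappa_q(v)\big).
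\]
There are $f$ possible tuples, which we identify with $[f]$ in lexicographic order. If an edge is oriented from $u$ to $v$, then $\psi(u)<\psi(v)$. Let $F$ be the graph on $[f]$ whose edges are the pairs $\psi(u)\psi(v)$ with $uv\in E(H)$, and let $\cQ_j$ partition $[f]$ according to the entry $\kappa_j$. Then $\cQ_j$ keeps $\psi(u)\psi(v)$ if and only if $\cP_j$ keeps $uv$. So the $\cQ_j$ form a $(q,a,f)$-system for $F$.

Apply Lemma~\ref{lem:template} to $F$ and $\chi$. We abbreviate $g(\psi(v))$ to $g(v)$, and we call the color in (i) red. For a fine index $i$, let $H_i$ be the spanning subgraph of $H$ formed by the edges $uv$ with $g_i(u)=g_i(v)$. Its components have at most $b$ vertices. Indeed, if the fibers of $g_i$ on $[f]$ form $\cQ_j$, then all edges of $H_i$ are kept by $\cP_j$. Otherwise $\psi$ maps all edges of $H_i$ onto the same pair, and then $H_i$ is a matching, because $\kappa_0$ is injective on neighborhoods.

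\medskip\noindent\textbf{Step 4: resampling.}
Introduce a variable $(i,S)$ for every fine $i$ and every component $S$ of $H_i$. Its class is $(i,g_i(v))$, where $v$ is any vertex of $S$. For an edge oriented from $u$ to $v$, let $\Xi_{uv}$ be the set of variables $(i,S)$ with $S\cap\{u,v\}\ne\varnothing$, and impose the constraint $(\Xi_{uv},c_{r(u)r(v)})$. The variables in $\Xi_{uv}$ have distinct classes, since $g_i(u)\ne g_i(v)$ whenever $u$ and $v$ lie in different components of $H_i$. A variable $(i,S)$ occurs in at most $b\Delta$ constraints. As $S$ is connected and $r$ is a homomorphism, the functions of these constraints lie in $\cC_{r(v)}$ for any $v\in S$, and $r(v)$ is not bad. So Lemma~\ref{lem:resample} applies.

Given any assignment that it produces, define $x(v)\in[M]^Q$ as follows. For fine $i$, let $x_i(v)$ be the value of the variable $(i,S)$ with $v\in S$. For all other $i$, let $x_i(v)=y_{i,g_i(v)}$. Consider an edge oriented from $u$ to $v$. The strings $x(u)$ and $x(v)$ agree wherever $g(u)$ and $g(v)$ do. By Lemma~\ref{lem:template}(ii), the vertices $(r(u),x(u))$ and $(r(v),x(v))$ are therefore adjacent in $G$. Moreover, $y'=y^{\Xi_{uv}}$ satisfies $y'[g(u)]=x(u)$ and $y'[g(v)]=x(v)$. So the color of this edge is
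\[
c_{r(u)r(v)}(y')\big(g(u),g(v)\big)=c_{r(u)r(v)}(y)\big(g(u),g(v)\big)=\chi\big(g(u),g(v)\big),
\]
which is red. Hence $v\mapsto(r(v),x(v))$ is a homomorphism from $H$ to the red subgraph of $G$.

\medskip\noindent\textbf{Step 5: injectivity.}
We finally use the free choices in Lemma~\ref{lem:resample}. Let $i_1<\dots<i_P$ be the fine indices, so that $P\ge(1-\eps)Q$. The variables are assigned index by index, in this order. A \emph{$p$-cell} is a maximal set of vertices of $H$ on which $r,x_{i_1},\dots,x_{i_p}$ are all constant. We ensure that every $p$-cell has at most $\Gamma^{P-p}$ vertices. This holds for $p=0$, because $s\le\Gamma^P$.

Suppose that it holds for $p-1$ and that we are about to assign $(i_p,S)$. For $v\in S$, call a value \emph{full} if $\Gamma^{P-p}$ vertices in the $(p-1)$-cell of $v$ have already received it in coordinate $i_p$. Each $v$ has at most $\Gamma$ full values. Since $b\Gamma<\gamma M$, we can choose a value that is full for no vertex of $S$. The vertices of $S$ have distinct images under $r$, so they lie in distinct cells, and the bound is maintained.

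At the end, every $P$-cell is a single vertex. Our homomorphism is then injective, and $G$ contains a red copy of $H$.\qed

\section{The lower bound}\label{sec:lower}
The coloring below follows R\"odl and Szemer\'edi~\cite{RS}, and the idea of choosing the components of $H$ at random is due to Tikhomirov~\cite{Tik}. We use denser components, and count them precisely enough to get the exponent $1-2/\Delta$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For bounded $t$ both statements are witnessed by a path, so assume that $t$ is large in terms of $\Delta$. Let $T_0$ be the binary tree on $[t]$ in which each $i\ge2$ is joined to $\lfloor i/2\rfloor$. Its diameter is at most $2\log_2t$. Put $m=\lfloor(\Delta/2-1)t\rfloor-\Delta(\Delta+1)$, so that $t/3\le m\le\Delta t$. Let $\cF$ be the family of graphs on $[t]$ of maximum degree at most $\Delta$ that arise by adding $m$ edges to $T_0$.

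Add the edges one at a time. When $i$ edges remain to be added, at least $2i/\Delta+2(\Delta+1)$ vertices have degree less than $\Delta$, and so there are at least $(i/\Delta)^2$ choices for the next edge. Dividing by the $m!$ possible orders, we get
\[
|\cF|\ge m!\,\Delta^{-2m}\ge\big(m/(e\Delta^2)\big)^m.
\]

Put $C_0=9e^2\Delta^2$, $d=\frac14C_0^{-\Delta}t^{1-2/\Delta}$ and $N=\lceil t^{2\log_2t+1}\rceil$. Call a graph \emph{small} if it has at most $N$ vertices and maximum degree at most $d$. There are at most $Nd^t$ embeddings of $T_0$ into a small graph $U$, and the image of each spans at most $td$ edges. So $U$ contains copies of at most $Nd^t(etd/m)^m$ members of $\cF$. As a proportion of $\cF$, this is at most
\begin{equation}\label{eq:small}
Nd^t(C_0d/t)^m\le N\,t^{(1-2/\Delta)t-2m/\Delta}\,4^{-t}\le Nt^{2\Delta+3}4^{-t}\le2^{-t}.
\end{equation}
Call a sequence $F_1,\dots,F_h$ of members of $\cF$ \emph{diverse} if every small graph contains copies of at most $h/t$ of its terms.

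\medskip\noindent\textbf{Claim.}
\emph{Suppose that $F_1,\dots,F_h$ is diverse and $e(G)<nd/(16\Delta)$. Then there is an index $i$ such that $G$ is not a $2$-color host for any graph $H\supseteq F_i$ with maximum degree at most $\Delta$ and at least $n/4$ edges.}

\medskip
Let $X$ be the set of vertices of $G$ of degree more than $d$, so that $|X|\le2e(G)/d$. Every copy of a member of $\cF$ in $G-X$ through a vertex $v$ lies in the ball of radius $2\log_2t$ around $v$ in $G-X$, and this ball is small. Hence $v$ lies in a copy of $F_i$ in $G-X$ for at most $h/t$ indices $i$. At most $2e(G)$ vertices are not isolated. So for some $i$, the set $Y$ of vertices covered by copies of $F_i$ in $G-X$ has size at most $2e(G)/t\le2e(G)/d$. Color the edges meeting $X\cup Y$ blue and all other edges red. There is no red $F_i$. A blue subgraph of maximum degree at most $\Delta$ has at most $\Delta|X\cup Y|<n/4$ edges. This proves the claim.

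\medskip
A disjoint union of $\lfloor n/t\rfloor$ members of $\cF$, padded with isolated vertices to order $n$, belongs to $\mathcal H$ and has at least $n/4$ edges. By~\eqref{eq:small}, the list of all members of $\cF$ is diverse. Applying the claim to this list, with $H$ built from copies of $F_i$, proves the first statement.

For the second, let $h=\lfloor n/t\rfloor$ and $j=\lceil h/t\rceil$, and choose $F_1,\dots,F_h\in\cF$ independently and uniformly. By~\eqref{eq:small}, a given small graph contains at least $j$ of them with probability at most
\[
\binom hj2^{-tj}\le(et2^{-t})^j\le2^{-j}.
\]
Up to isomorphism and isolated vertices, there are fewer than $2^{N^2}$ small graphs. Since $tN=e^{O(\log^2t)}$, we have $j\ge N^2$ when $t\le e^{c\sqrt{\log n}}$ and $c$ is small enough. So some outcome is diverse. Let $H$ be the padded disjoint union of its terms. The claim gives $\hat r_2(H)\ge nd/(16\Delta)$.
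\end{proof}

\appendix
\section{Appendix}
\begin{proof}[Proof of Lemma~\ref{lem:resample}]
Put $N=dL$. A \emph{test of level $j\in[L]$} for $\cC$ is a list $(c_1,\sigma_1),\dots,(c_p,\sigma_p)$ with $p\le d$, where each $c_\nu$ belongs to $\cC$ and each $\sigma_\nu$ is a partial map from $[j-1]$ to $[N]$. The total number of tests for $\cC$ is at most some $\Lambda=\Lambda(d,L)$. Choose $1=\eta_0>\eta_1>\dots>\eta_L>0$ successively so that
\begin{equation}\label{eq:eta}
\Lambda K^d\sqrt{\eta_1}\le\delta\qquad\text{and}\qquad\sqrt{\eta_j}\,(2N/\eta_{j-1})^N<1\quad\text{for all }j\in[L].
\end{equation}
Let $\gamma=\eta_L/2$.

\medskip\noindent\textbf{Typical vectors.}
Fix a test of level $j$. For $u\in[M]^N$ and $x\in[M]$, let $y^\nu(u,x)$ be obtained from $y$ by writing $x$ into coordinate $j$, and $u_{\sigma_\nu(i)}$ into each coordinate $i$ in the domain of $\sigma_\nu$. Call $u$ \emph{dangerous} if fewer than $\eta_jM$ values $x$ satisfy
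\begin{equation}\label{eq:same}
c_\nu\big(y^\nu(u,x)\big)=c_\nu\big(y^\nu(u,y_j)\big)\qquad\text{for all }\nu\in[p].
\end{equation}
Let $\Typ(\cC)$ be the set of those $y$ for which, in every test of every level $j$, the proportion of dangerous $u$ is at most $\sqrt{\eta_j}$.

Let $y$ be uniformly random. Fix a test of level $j$, a vector $u$, and all coordinates of $y$ other than $y_j$. The map $x\mapsto\big(c_\nu(y^\nu(u,x))\big)_{\nu\in[p]}$ is now determined, and it has at most $K^d$ fibers. The vector $u$ is dangerous exactly when $y_j$ falls into a fiber of size less than $\eta_jM$, which has probability at most $K^d\eta_j$. By Markov's inequality and a union bound over the tests, $y\notin\Typ(\cC)$ with probability at most $\Lambda K^d\sqrt{\eta_1}\le\delta$.

\medskip\noindent\textbf{The assignment.}
Now fix $y$ and a list of constraints as in the lemma. Let $\xi$ be a variable of class $j$, occurring in the constraints $(\Xi_1,c_1),\dots,(\Xi_p,c_p)$. Its \emph{predecessors} are the variables of class less than $j$ in $\Xi_1\cup\dots\cup\Xi_p$. There are at most $N$ of them, and we identify them with distinct elements of $[N]$. Let $\sigma_\nu(i)$ be the predecessor of class $i$ in $\Xi_\nu$, if there is one. This defines a test of level $j$ for a set $\cC$ with $y\in\Typ(\cC)$. Whether $u$ is dangerous for this test depends only on the coordinates of $u$ that correspond to predecessors.

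Given a partial assignment, the \emph{risk} of $\xi$ is the proportion of dangerous vectors among those $u$ that agree with the values of the assigned predecessors. We maintain two properties:
\begin{enumerate}
\item[(a)] all constraints are satisfied;
\item[(b)] a variable of class $j$ with $\ell$ assigned predecessors has risk at most $\sqrt{\eta_j}\,(2N/\eta_{j-1})^\ell$.
\end{enumerate}
Both hold before any variable is assigned.

Suppose that the next variable $\xi$ has class $j$. All of its predecessors have been assigned, so its risk is $0$ or $1$. By (b) and~\eqref{eq:eta}, it is $0$. Let $u$ agree with the values of the predecessors, so that $u$ is not dangerous. The assigned variables of $\Xi_\nu$ are exactly those of class less than $j$. Hence $y^{\Xi_\nu}$ currently equals $y^\nu(u,y_j)$, and it becomes $y^\nu(u,x)$ if we give $\xi$ the value $x$. By~\eqref{eq:same}, at least $\eta_jM$ values $x$ preserve (a).

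The variable $\xi$ is a predecessor of at most $N$ variables $\xi'$, and each of these has a class $j'>j$. The average over all $x\in[M]$ of the new risk of $\xi'$ equals its present risk. By Markov's inequality, at most $M\eta_{j'-1}/(2N)\le M\eta_j/(2N)$ values increase this risk by a factor of more than $2N/\eta_{j'-1}$. Discarding these values for all $\xi'$ leaves at least $\eta_jM/2\ge\gamma M$ values, each of which preserves both (a) and (b).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} P.~Allen and J.~B\"ottcher. Partition universality for graphs of bounded degeneracy and degree. arXiv:2211.15819.
\bibitem{AC} N.~Alon and M.~Capalbo. Optimal universal graphs with deterministic embedding. In \emph{Proc.\ 19th SODA}, 2008.
\bibitem{ACKRRS} N.~Alon, M.~Capalbo, Y.~Kohayakawa, V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi. Universality and tolerance. In \emph{Proc.\ 41st FOCS}, 2000.
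\bibitem{ADJMNS} N.~Alon, N.~Dodson, C.~Jackson, R.~McCarty, R.~Nenadov and L.~Southern. Universality for graphs with bounded density. arXiv:2311.05500.
\bibitem{AST} N.~Alon, P.~Seymour and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J.\ Amer.\ Math.\ Soc.} 3 (1990), 801--808.
\bibitem{Beck} J.~Beck. On size Ramsey number of paths, trees, and circuits.~I. \emph{J.\ Graph Theory} 7 (1983), 115--129.
\bibitem{Berger} S.~Berger, Y.~Kohayakawa, G.~S.~Maesaka, T.~Martins, W.~Mendon\c{c}a, G.~O.~Mota and O.~Parczyk. The size-Ramsey number of powers of bounded degree trees. \emph{J.\ London Math.\ Soc.} 103 (2021), 1314--1332.
\bibitem{CDMM} M.~Campos, G.~Dahia, J.~P.~Marciano and G.~O.~Mota. Size-Ramsey for bounded-degree graphs via containers. arXiv:2612.15401.
\bibitem{CFS} D.~Conlon, J.~Fox and B.~Sudakov. Ramsey numbers of sparse hypergraphs. \emph{Random Structures Algorithms} 35 (2009), 1--14.
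\bibitem{CNT} D.~Conlon, R.~Nenadov and M.~Truji\'c. On the size-Ramsey number of grids. \emph{Combin.\ Probab.\ Comput.} 32 (2023).
\bibitem{DW} M.~Distel and D.~R.~Wood. Tree-partitions with small bounded degree trees. arXiv:2210.12577.
\bibitem{DKMPS} N.~Dragani\'c, M.~Kaufmann, D.~Munh\'a Correia, K.~Petrova and R.~Steiner. Size-Ramsey numbers of structurally sparse graphs. arXiv:2307.12028.
\bibitem{DP} N.~Dragani\'c and K.~Petrova. Size-Ramsey numbers of graphs with maximum degree three. \emph{J.\ London Math.\ Soc.} 111 (2025), e70116.
\bibitem{Dvorak} Z.~Dvo\v{r}\'ak. Sublinear separators, fragility and subexponential expansion. \emph{European J.\ Combin.} 52 (2016).
\bibitem{EFRS} P.~Erd\H{o}s, R.~J.~Faudree, C.~C.~Rousseau and R.~H.~Schelp. The size Ramsey number. \emph{Period.\ Math.\ Hungar.} 9 (1978), 145--161.
\bibitem{FP} J.~Friedman and N.~Pippenger. Expanding graphs contain all small trees. \emph{Combinatorica} 7 (1987), 71--76.
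\bibitem{GRS} R.~L.~Graham, B.~L.~Rothschild and J.~H.~Spencer. \emph{Ramsey Theory}, 2nd ed. Wiley, 1990.
\bibitem{HHM} J.~H\k{a}z\l{}a, T.~Holenstein and E.~Mossel. Product space models of correlation: between noise stability and additive combinatorics. \emph{Discrete Analysis} 2018:20.
\bibitem{KLWY} N.~Kam\v{c}ev, A.~Liebenau, D.~R.~Wood and L.~Yepremyan. The size Ramsey number of graphs with bounded treewidth. \emph{SIAM J.\ Discrete Math.} 35 (2021), 281--293.
\bibitem{KT} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J.\ ACM} 49 (2002), 616--639.
\bibitem{KRSS} Y.~Kohayakawa, V.~R\"odl, M.~Schacht and E.~Szemer\'edi. Sparse partition universal graphs for graphs of bounded degree. \emph{Adv.\ Math.} 226 (2011), 5041--5065.
\bibitem{LT} R.~J.~Lipton and R.~E.~Tarjan. Applications of a planar separator theorem. \emph{SIAM J.\ Comput.} 9 (1980), 615--627.
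\bibitem{Ramsey} F.~P.~Ramsey. On a problem of formal logic. \emph{Proc.\ London Math.\ Soc.} 30 (1930), 264--286.
\bibitem{RS} V.~R\"odl and E.~Szemer\'edi. On size Ramsey numbers of graphs with bounded degree. \emph{Combinatorica} 20 (2000), 257--262.
\bibitem{RWZ} M.~Romero, M.~Wrochna and S.~\v{Z}ivn\'y. Pliability and approximating Max-CSPs. \emph{J.\ ACM} 70 (2023).
\bibitem{Tik} K.~Tikhomirov. On bounded degree graphs with large size-Ramsey numbers. \emph{Combinatorica} 44 (2024), 9--14.
\end{thebibliography}
\end{document}
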